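\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\B}{\mathbf{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\fa}{\mathbf{a}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}

\begin{document}
\title[The Tits alternative for Artin groups]
{The Tits alternative for Artin groups\\ and singular Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any Coxeter matrix, each subgroup of the associated
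Artin group either contains a non-abelian free group or is finitely
generated, virtually abelian and undistorted. The same holds for the
enveloping group of the singular Artin monoid. The proof uses finite
dimensional unitary representations of the pure Artin group which come
from quantum Kac-Moody algebras.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

\subsection{Brief introduction}\label{s1.1}

Singular braid monoids and the desingularization map
$\tau_s\mapsto\sigma_s-\sigma_s^{-1}$ provide the algebraic setting for
Vassiliev invariants of braids, see \cite{Bir}. Both make sense for any
Coxeter matrix. In \cite{JZ}, the resulting singular Artin monoids are
studied through their images in Hecke algebras, in diagram monoids and
among derived endofunctors of category $\mathcal{O}$. The Hecke algebra is
a basic source of Vassiliev invariants: it depends on a parameter $v$, and
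all pure braids become trivial at $v=1$. One would like to use deformations
of this kind to understand the underlying groups themselves.

A long-standing question about these groups is whether they satisfy the
{\em Tits alternative}: is each subgroup without non-abelian free subgroups
virtually solvable? For linear groups in characteristic zero, this is the
theorem of \cite{Ti}. It therefore holds for Artin groups of spherical type,
which are linear by \cite{Big,Kr,CW,Di}. Their solvable subgroups were
described earlier in \cite{Be}. Geometric methods give the alternative in
type FC, see \cite{MP}, in large type, see \cite{OP}, and in dimension two,
see \cite{Mart}. The recent preprints \cite{Oa,Oc} settle the $K(\pi,1)$
conjecture, the parabolic intersection conjecture and the word problem for
all Artin groups. However, linearity remains unknown in general, and some
Artin groups have no geometric action on a proper $\mathrm{CAT}(0)$ space,
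see \cite{Ob}. As far as we know, the Tits alternative has remained open.
We prove it for all Artin groups.

\subsection{Story of the proof: how and why}\label{s1.2}

Marin showed in \cite{Mar} that representations which become trivial on
pure braids at $v=1$ have strong group theoretic consequences, provided that
they are faithful. Our starting point is that a family of such
representations can replace a single faithful one in the theorem of Tits,
if its members are {\em unitary}.

Indeed, a unitary linear group without non-abelian free subgroups is
virtually abelian. If it is trivial at $v=1$, then it is abelian. Being
abelian, unlike being virtually solvable, can be tested in a family of
representations of unbounded dimension. We take as our family the weight
spaces of integrable modules over a quantum Kac-Moody algebra. Most of the
work goes into showing that this family loses no information.

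\subsection{Results: the Tits alternative}\label{s1.3}

Our main result is Theorem~\ref{main}. For any Coxeter matrix, it says the
following.
\begin{itemize}
\item Each subgroup of the Artin group either contains a non-abelian free
group or is finitely generated, virtually abelian and undistorted.
\item The same holds for the singular Artin group.
\item Each subgroup of the pure Artin group either contains a non-abelian
free group or is abelian.
\end{itemize}
In particular, the solvable subgroups of an Artin group behave like those
of a $\mathrm{CAT}(0)$ group, despite the example in \cite{Ob}.

We use the $K(\pi,1)$ theorem of \cite{Oa} once, to bound the ranks of
abelian subgroups. The third statement, and the Tits alternative in its
classical form, do not depend on it.

\subsection{Results: the representations}\label{s1.4}

The properties of our representations are collected in
Theorem~\ref{unitary}. We did not find their joint faithfulness in the
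literature, so we prove it, in two steps. First, we let the Artin group act
on sequences of elements of a pro-unipotent Kac-Moody group and show that
this action is faithful, see Theorem~\ref{faithful}. Second, we pass to the
quantum group using the global bases of Kashiwara, Kim, Oh and Park, see
\cite{KKa,KKb}. In finite type, a related faithfulness result is proved in
\cite{KKc}.

Several ideas in the first step come from elsewhere. The action is a
classical limit of the one in \cite{KKb} and a relative of those in
\cite{DKP,Boa,Fr}. Unfolding of Coxeter matrices is as in \cite{Cr,Pa,HL}.
Following a set of roots, or an extreme degree, along a positive braid goes
back to \cite{Kr,BT}. From \cite{Oa,Oc} we take the strategy of adding a
framing vertex and lowering paths with respect to a height defined by the
top layer. Those papers work with complexes over zigzag algebras. Our
heights, and the proofs of their properties, are different.

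\subsection{Structure: preliminaries}\label{s1.5}

Section~\ref{s2} introduces the groups. The first step above occupies
Sections~\ref{s3} and \ref{s4}. Section~\ref{s5} lists the results on
quantum groups that we need, Section~\ref{s6} contains the second step, and
the main theorem is proved in Section~\ref{s7}.

\section{Artin groups and singular Artin groups}\label{s2}

\subsection{Coxeter groups}\label{s2.1}

Fix a finite set $S$ and a Coxeter matrix $(m_{s,t})_{s,t\in S}$ with
Coxeter group $W$. A subset $J\subset S$ is {\em spherical} if the subgroup
$W_J$ which it generates is finite. In this case, $w_J$ denotes the longest
element of $W_J$.

Add a new element $o$, set $\hat S=S\sqcup\{o\}$ and put $m_{s,o}=\infty$,
for $s\in S$. Let $V$ be the real vector space with basis $\alpha_s$, where
$s\in\hat S$, and with the symmetric form
$(\alpha_s,\alpha_t)=-2\cos(\pi/m_{s,t})$. The group $W$ acts on $V$ via
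$s(x)=x-(x,\alpha_s)\alpha_s$, and hence also on $V^*$. The element $o$ will
never act. We refer to \cite{Bou,Da} for standard facts on Coxeter groups.

\subsection{Artin groups}\label{s2.2}

The Artin group $\B=\B(W)$ has generators $\sigma_s$, for $s\in S$, and
relations $\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$,
with $m_{s,t}<\infty$ factors on each side. The {\em pure Artin group} $\PP$
is the kernel of $\B\to W$. For $w\in W$, let $\sigma_w$ be the lift of a
reduced expression of $w$. For $J\subset S$, let $\B_J$ and $\B_J^+$ be the
subgroup and the submonoid generated by the $\sigma_s$ with $s\in J$, and
set $\B^+=\B_S^+$.

We write $b\leq c$ if $c\in\B^+b$. A {\em path} in $\B$ is a finite sequence
in which neighbors differ by left multiplication with some
$\sigma_s^{\pm1}$. Connectedness of subsets of $\B$ refers to such paths.

Let $J$ be spherical. By \cite{BS,vdL}, each element of $\B_J$ has the form
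$y^{-1}x$, where $x,y\in\B_J^+$. Further, any two elements of $\B_J^+$ have a
least common right multiple. For $\sigma_s$ and $\sigma_t$, it equals
$\sigma_{w_{\{s,t\}}}$.

\subsection{Singular Artin groups}\label{s2.3}

The singular Artin monoid is obtained from $\B$ by adding generators
$\tau_s$, for $s\in S$, and the following relations:
\begin{itemize}
\item $\tau_s\sigma_s=\sigma_s\tau_s$;
\item $\tau_sa=a\tau_{s'}$, where $s\neq t$, the word
$a=\sigma_t\sigma_s\cdots$ has $m_{s,t}-1<\infty$ factors, and $s'=s$ for even
$m_{s,t}$, while $s'=t$ for odd $m_{s,t}$;
\item $\tau_s\tau_t=\tau_t\tau_s$, if $m_{s,t}=2$.
\end{itemize}
The group with the same presentation is the {\em singular Artin group}
$\mathbf{SG}(W)$. The monoid embeds into it, see \cite{GP}, which is also the
source of the following decomposition.

\begin{lemma}\label{raag}
The kernel of the map $\mathbf{SG}(W)\to\B$ which sends all $\tau_s$ to $e$
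is a right-angled Artin group, possibly of infinite rank, whose standard
generators are the elements $b\tau_sb^{-1}$, for $b\in\B$ and $s\in S$. Each
clique in its commutation graph has at most $|S|$ vertices.
\end{lemma}

\begin{proof}
Apply the Reidemeister-Schreier method with transversal $\B$. Relations of
the first two kinds only identify some of the generators $b\tau_sb^{-1}$, and
those of the third kind say that some of them commute. The reflection given
by the image of $b\sigma_sb^{-1}$ in $W$ is preserved by the identifications.
Adjacent generators give reflections with orthogonal roots, and pairwise
orthogonal roots are linearly independent.
\end{proof}

\subsection{A lemma on parabolic subgroups}\label{s2.4}

For $J\subset S$, let ${}^JW$ be the set of shortest representatives of the
cosets $W_Jw$.

\begin{lemma}\label{retract}
Let $u\in{}^JW$ and $t\in S$ be such that $(u\alpha_t,\alpha_j)=0$, for all
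$j\in J$. Set $p=\sigma_u\sigma_t\sigma_u^{-1}$. If both $y$ and
$y'=pyp^{-1}$ belong to $\B_J$, then $y=y'$.
\end{lemma}

\begin{proof}
We use the construction behind the standard retraction onto $\B_J$,
cf. \cite{BP}. For $x\in{}^JW$ and $s\in S$, either $x\alpha_s=\alpha_j$, for
some $j\in J$, or $xs\in{}^JW$. For $a\in\B_J$, put
$(a,x)\sigma_s=(a\sigma_j,x)$ in the first case and $(a,x)\sigma_s=(a,xs)$ in
the second.

This is a right action of $\B$ on $\B_J\times{}^JW$. To check the braid
relation for $s$ and $s'$, note that the stabilizer of $W_Jx$ in
$W_{\{s,s'\}}$ is parabolic. If it is trivial, neither side changes $a$. If
it has order two, both sides multiply $a$ by $\sigma_j$, for the unique
$j\in J$ with $\alpha_j$ in the span of $x\alpha_s$ and $x\alpha_{s'}$.
Otherwise, we obtain the two sides of a braid relation in $\B_J$.

The reflection $r=utu^{-1}$ fixes all $\alpha_j$, so
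$(a,x)\mapsto(a,rx)$ is a permutation which commutes with this action.
From $(a,e)\sigma_u=(a,u)$ we get
$(a,r)\sigma_u=(a,ut)=(a,e)\sigma_u\sigma_t$, that is, $(a,e)p=(a,r)$.
Similarly, $(a,e)y=(ay,e)$ and $(a,r)y=(ay,r)$. Now apply $py=y'p$ to $(e,e)$.
\end{proof}

\section{An action on sequences of unipotent elements}\label{s3}

\subsection{Unfolding}\label{s3.1}

Let $E$ be the set of pairs $\varepsilon=\{s,t\}$ with
$3\leq m_\varepsilon:=m_{s,t}<\infty$. Set
\[
X=\prod_{\varepsilon\in E}\{1,\dots,m_\varepsilon-1\},\qquad
I=\hat S\times X,\qquad I_s=\{s\}\times X.
\]
Define a symmetric generalized Cartan matrix $(c_{i,j})_{i,j\in I}$ as
follows. For different $i=(s,x)$ and $j=(t,y)$, we put
\begin{itemize}
\item $c_{i,j}=-1$, if $\varepsilon=\{s,t\}\in E$,
$|x_\varepsilon-y_\varepsilon|=1$ and all other coordinates of $x$ and $y$
agree;
\item $c_{i,j}=-2$, if $m_{s,t}=\infty$ and $x=y$;
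\item $c_{i,j}=0$, otherwise.
\end{itemize}
Let $\fg$ be the corresponding Kac-Moody algebra over $\mathbb{Q}$, with
Chevalley generators $e_i,f_i,h_i$, simple roots $\alpha_i$, root lattice $Q$,
positive part $\fn$ and Weyl group $\tilde W$.

If $\{s,t\}\in E$, the diagram on $I_s\cup I_t$ is a disjoint union of
alternately colored diagrams of type $A_{m_{s,t}-1}$. In each of them, both
alternating products of $m_{s,t}$ color classes are reduced expressions of
the longest element, see \cite[Chapter~V, \S6, Exercise~2]{Bou}. Hence
$\sigma_s\mapsto\prod_{i\in I_s}\sigma_{s_i}$ defines homomorphisms
$\B\to\B(\tilde W)$ and $W\to\tilde W$.

Define an additive map $\pi:Q\to V$ by
\[
\pi(\alpha_{(s,x)})=\delta_x\alpha_s,\qquad\text{where}\quad
\delta_x=\prod_{\varepsilon\in E}
\sin\frac{\pi x_\varepsilon}{m_\varepsilon}\in(0,1].
\]
The identity $\sin(k-1)\phi+\sin(k+1)\phi=2\cos\phi\,\sin k\phi$ shows that
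this map is $W$-equivariant. It preserves signs of roots. Consequently,
reduced expressions in $W$ are sent to reduced expressions in $\tilde W$.
We identify $W$ with its image. For $\xi\in V^*$ and $\beta\in Q$, we write
$\xi(\beta)$ for $\xi(\pi(\beta))$.

\subsection{The action}\label{s3.2}

Let $N$ be the pro-unipotent group whose Lie algebra is the completion of
$\fn$. Its coordinate algebra $R$ is the graded dual of $U(\fn)$. It is a
$Q$-graded polynomial algebra. Let $x_i\in R$ be the additive character of
$N$ which is dual to $e_i$.

For $w\in\tilde W$, let $\fn_w$ and $\fn^w$ be the sums of the positive root
spaces $\fg_\beta$ with $w\beta<0$ and $w\beta>0$, respectively. For the
corresponding subgroups, multiplication gives isomorphisms
$N_w\times N^w\to N$ and $N^w\times N_w\to N$.

The automorphisms
$\dot s_i=\exp(\mathrm{ad}\,e_i)\exp(-\mathrm{ad}\,f_i)\exp(\mathrm{ad}\,e_i)$
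satisfy the braid relations, so $\dot w$ is defined by any reduced
expression. They commute with the Chevalley involution $\omega$, where
$\omega(e_i)=-f_i$. We have isomorphisms $\dot w:N^w\to N^{w^{-1}}$ and
$\omega\dot w:N_w\to N_{w^{-1}}$. For $n=(n_k)\in N^{\mathbb{Z}}$, write
$n_k=u_ky_k$, with $u_k\in N_w$ and $y_k\in N^w$, and set
\begin{equation}\label{action}
\sigma_w(n)_k=\dot w(y_k)\cdot\omega\dot w(u_{k+1}).
\end{equation}
This is a polynomial map with a polynomial inverse.

\begin{proposition}\label{act}
Formula \eqref{action} defines an action of $\B(\tilde W)$, and hence of
$\B$, on $N^{\mathbb{Z}}$.
\end{proposition}

\begin{proof}
Assume that $\ell(w'w)=\ell(w')+\ell(w)$. Then $y_k=u'_ky'_k$, with
$\dot w(u'_k)\in N_{w'}$ and $y'_k\in N^{w'w}$, and we have
$u_ku'_k\in N_{w'w}$. In
\[
\sigma_w(n)_k=\dot w(u'_k)\cdot\big(\dot w(y'_k)\,\omega\dot w(u_{k+1})\big),
\]
the second factor belongs to $N^{w'}$. Therefore
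$\sigma_{w'}\sigma_w(n)_k=
\dot w'\dot w(y'_k)\cdot\omega\dot w'\dot w(u_{k+1}u'_{k+1})$,
which is $\sigma_{w'w}(n)_k$.
\end{proof}

Let $\cR=\bigotimes_{k\in\mathbb{Z}}R$ be the coordinate algebra of
$N^{\mathbb{Z}}$, with the action $(bf)(n)=f(b^{-1}n)$. This action commutes
with the shift of indices. Let $\cR_{\leq m}$ consist of the functions which
only depend on the $n_k$ with $k\leq m$. For $a\in\fn$ and
$f\in\cR_{\leq0}$, let $a\cdot f$ be the derivative of $f$ along
$n_0\mapsto n_0\exp(\epsilon a)$. This makes $\cR_{\leq0}$ an $\fn$-module.

\begin{lemma}\label{image}
Let $w\in W$.
\begin{enumerate}[$($a$)$]
\item\label{image.1}
$\sigma_w\cR_{\leq0}=\{f\in\cR_{\leq0}\,:\,\fn_{w^{-1}}\cdot f=0\}$.
\item\label{image.2} If $f\in\cR_{\leq0}$ and $\fn^w\cdot f=0$, then
$\sigma_wf\in\cR_{\leq-1}$.
\item\label{image.3} If $m_{s,t}<\infty$, then
$\sigma_s\cR_{\leq0}\cap\sigma_t\cR_{\leq0}=\sigma_{w_{\{s,t\}}}\cR_{\leq0}$.
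\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma_w(n)_k=y'_ku'_k$, with $y'_k\in N^{w^{-1}}$ and
$u'_k\in N_{w^{-1}}$. By \eqref{action}, $\sigma_w$ turns functions of $y_k$
into functions of $y'_k$, and functions of $u_k$ into functions of $u'_{k-1}$.
So $\sigma_w\cR_{\leq0}$ consists of the functions in $\cR_{\leq0}$ which do
not depend on $u'_0$. This is Claim~\eqref{image.1}. In
Claim~\eqref{image.2}, the assumption says that $f$ does not depend on $y_0$,
and the claim follows. Claim~\eqref{image.3} follows from
Claim~\eqref{image.1}, as $\fn_s$ and $\fn_t$ generate the Lie algebra
$\fn_{w_{\{s,t\}}}$.
\end{proof}

\subsection{Support functions}\label{s3.3}

For $f\in\cR_{\leq0}$, let $\Pi(f)$ be the finite set of positive roots
$\beta$ such that $\fg_\beta\cdot f\neq0$. Define a convex function on $V^*$ by
\[
\Phi_f(\xi)=\max\big(\{0\}\cup\{\xi(\beta)\,:\,\beta\in\Pi(f)\}\big).
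\]

\begin{lemma}\label{fold}
Let $f\in\cR_{\leq0}$, $s\in S$ and $\xi\in V^*$, with $\xi(\alpha_s)\geq0$.
Then
\begin{enumerate}[$($a$)$]
\item\label{fold.1} $\Phi_{\sigma_sf}(\xi)=\Phi_f(s\xi)$;
\item\label{fold.2} $\Phi_{\sigma_sf}(\xi)\leq\Phi_{\sigma_sf}(s\xi)$;
\item\label{fold.3}
$\Phi_f(\xi)\leq\max\big(\Phi_{\sigma_sf}(s\xi),\xi(\alpha_s)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $f'=\sigma_sf$, so that $\fn_s\cdot f'=0$. Write $\sigma_s(n)_0=y'u'$ as
above. For $a$ in the ideal $\fn^s$, we have
$y'u'\exp(\epsilon a)=y'\exp(\epsilon\,\mathrm{Ad}(u')a)u'$. The element $u'$ is
determined by $n_1$, on which $f$ does not depend. Hence
\begin{equation}\label{ann}
a\cdot f'=0\quad\Longleftrightarrow\quad
\dot s^{-1}(\mathrm{Ad}(u')a)\cdot f=0,\ \text{ for all }u'\in N_s.
\end{equation}
Let $Q_s=\sum_{i\in I_s}\mathbb{Z}_{\geq0}\alpha_i$. We make three
observations.
\begin{enumerate}[(i)]
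\item If $\beta\in\Pi(f)\setminus Q_s$, then $s\beta\in\Pi(f')$.
\item If $\beta'\in\Pi(f')$, then $s\beta\in\beta'+Q_s$, for some
$\beta\in\Pi(f)$.
\item If $\beta'\in\Pi(f')$, then $\Pi(f')$ intersects $s\beta'-Q_s$.
\end{enumerate}
The first two follow from \eqref{ann}, where for (i) we take $u'=e$. To prove
(iii), let $i\in I_s$ be such that $k=\beta'(h_i)>0$. Then
$\fg_{\beta'}=(\mathrm{ad}\,e_i)^k\fg_{s_i\beta'}$. The annihilator of $f'$ is a
Lie subalgebra containing $e_i$, so $s_i\beta'\in\Pi(f')$. Applying all these
commuting reflections $s_i$ in turn, we get (iii).

Since $s\xi$ is non-positive on $Q_s$, (i) and (ii) give
Claim~\eqref{fold.1}, and (iii) gives Claim~\eqref{fold.2}.
Claim~\eqref{fold.3} follows from (i) and $\delta_x\leq1$.
\end{proof}

\section{Faithfulness of the action on sequences}\label{s4}

\subsection{The statement}\label{s4.1}

Fix $\mathtt{o}\in I_o$ and let $\mathtt{x}\in\cR$ be the function
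$n\mapsto x_{\mathtt{o}}(n_0)$.

\begin{theorem}\label{faithful}
If $b\in\B$ and $b\mathtt{x}\in\mathbb{Q}\mathtt{x}$, then $b=e$.
\end{theorem}

Until Subsection~\ref{s4.7}, we fix an arbitrary $f\in\cR$ and set
\[
\cP_m=\{b\in\B\,:\,bf\in\cR_{\leq m}\},\qquad\cP=\cP_0.
\]
By Lemma~\ref{image}\eqref{image.1}, we have $\B^+\cP_m\subset\cP_m$. Our goal
is to show that $\cP$ is connected, with control over the heights of paths.

\subsection{Proof: lower bounds}\label{s4.2}

\begin{lemma}\label{meet}
Let $J$ be spherical. If $b,b'\in\cP$ and $b'\in\B_Jb$, then $b$ and $b'$
have a common lower bound in $\cP$.
\end{lemma}

\begin{proof}
Choose $x,y\in\B_J^+$ with $xb=yb'=:c$, and a common right multiple
$z\in\B_J^+$ of $x$ and $y$. Let $D$ be the finite set of left divisors $d$ of
$z$ in $\B_J^+$ such that $d^{-1}c\in\cP$. It contains $x$ and $y$ and is closed
under taking left divisors. If $d\sigma_s,d\sigma_t\in D$, then
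$d\sigma_{w_{\{s,t\}}}\in D$ by Lemma~\ref{image}\eqref{image.3}. By the diamond
lemma, some $d\in D$ is a right multiple of all elements of $D$. Then
$d^{-1}c$ is the required lower bound.
\end{proof}

\subsection{Proof: a convex set}\label{s4.3}

Define $\rho\in V^*$ by $\rho(\alpha_s)=1$, for all $s\in\hat S$. Set
\begin{gather*}
\Omega=\Big\{\rho-(\gamma,{}_-)\,:\,
\gamma\in\sum_{s\in S}\mathbb{R}_{\geq0}\alpha_s\Big\},\\
\cK=\{\zeta\in\Omega\,:\,\zeta(\alpha_s)\geq0\text{ for all }s\in S\},
\qquad\cT=W\cK.
\end{gather*}
The set $\cK$ is a polyhedron. For $\zeta\in\cK$, put
$J(\zeta)=\{s\in S\,:\,\zeta(\alpha_s)=0\}$. The stabilizer of $\zeta$ in $W$ is
$W_{J(\zeta)}$.

\begin{lemma}\label{convex}
\hspace{1mm}
\begin{enumerate}[$($a$)$]
\item\label{convex.1} The set $\cT$ is convex, and each segment in $\cT$ is
covered by finitely many translates of $\cK$.
\item\label{convex.2} For $\zeta\in\cK$, the set $J(\zeta)$ is spherical.
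\item\label{convex.3} For $\zeta\in\cK\setminus\{\rho\}$, we have
$\zeta(\alpha_o)>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Induction on $\ell(w)$ gives $w\cK\subset\Omega$. So $\cT$ is the intersection
of all $w\Omega$ with the preimage in $V^*$ of the Tits cone of $W$. Now
Claim~\eqref{convex.1} follows from the corresponding properties of the Tits
cone.

Write $\zeta=\rho-(\gamma,{}_-)$, with $\gamma=\sum\gamma_s\alpha_s$. For
$s\in J=J(\zeta)$, we have
$\sum_{t\in J}\gamma_t(\alpha_t,\alpha_s)\geq(\gamma,\alpha_s)=1$. Thus
$\gamma_s>0$, and the symmetric matrix
$(\gamma_s\gamma_t(\alpha_s,\alpha_t))_{s,t\in J}$ is strictly diagonally
dominant. It is therefore positive definite, which proves
Claim~\eqref{convex.2}. Finally, $\zeta(\alpha_o)=1+2\sum\gamma_s$.
\end{proof}

\subsection{Proof: windows and heights}\label{s4.4}

Let $\mathcal{D}$ be the quotient of $\B\times\cK$ in which $(b,\zeta)$ is
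identified with $(b',\zeta)$ whenever $b'\in\B_{J(\zeta)}b$. We denote classes
by $[b,\zeta]$. The group $\B$ acts on $\mathcal{D}$ on the right, and the
stabilizer of $[b,\zeta]$ is $b^{-1}\B_{J(\zeta)}b$. For $c\in\B$, define
\[
\iota_c:\cT\to\mathcal{D},\qquad
\iota_c(w^{-1}\zeta)=[\sigma_wc,\zeta],\quad\text{for }w\in W,\ \zeta\in\cK.
\]
This is well-defined, as $\B_J\sigma_w$ only depends on $W_Jw$. We call
$\iota_c(\cT)$ the {\em window} of $c$. We have
$\iota_{cg}(\xi)=\iota_c(\xi)g$ and
\begin{equation}\label{shared}
\iota_{\sigma_sc}(\xi)=\iota_c(s\xi),\quad\text{if }\xi(\alpha_s)\geq0.
\end{equation}
Indeed, for such $\xi$, we can choose $w$ with $w\xi\in\cK$ and
$\ell(ws)>\ell(w)$.

For $b\in\cP$, define the {\em height} $h[b,\zeta]=\Phi_{bf}(\zeta)$. It does
not depend on the representative $b\in\cP$. Indeed, two representatives $b$
and $b'$ satisfy $xb=yb'$, for some $x,y\in\B^+_{J(\zeta)}$, and
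Lemma~\ref{fold}\eqref{fold.1} applies. The same lemma, \eqref{shared} and
induction on $\ell(w)$ give
\[
h(\iota_c(\xi))=\Phi_{cf}(\xi),\quad\text{for }c\in\cP,\ \xi\in\cT.
\]
For $c\in\cP$, let $H(c)$ be the infimum of $\Phi_{cf}$ on $\cT$.

\begin{lemma}\label{heights}
\hspace{1mm}
\begin{enumerate}[$($a$)$]
\item\label{heights.1} This infimum is attained, and the set $H(\cP)$ is
well-ordered.
\item\label{heights.2} For $c\in\cP$, the windows of $c$ and $\sigma_sc$ share a
point of height $H(\sigma_sc)$. In particular, $H(c)\leq H(\sigma_sc)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\Phi_{bf}$ is non-negative and is a maximum of finitely many linear
functions. So it attains a minimum $\mathtt{m}(b)$ on the polyhedron $\cK$.
Take any sequence $b_1,b_2,\dots$ in $\cP$. By the lemmata of Dickson and
Higman, see \cite{Hi}, there are $k<l$ such that each element of $\Pi(b_kf)$ is
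coordinate-wise less than or equal to some element of $\Pi(b_lf)$. Then
$\mathtt{m}(b_k)\leq\mathtt{m}(b_l)$. Hence $\mathtt{m}(\cP)$ is well-ordered.
As $H(c)=\inf_w\mathtt{m}(\sigma_wc)$, we get Claim~\eqref{heights.1}.

By Lemma~\ref{fold}\eqref{fold.2}, the minimum of $\Phi_{\sigma_scf}$ on $\cT$
is attained at some $\xi$ with $\xi(\alpha_s)\geq0$. So Claim~\eqref{heights.2}
follows from \eqref{shared}.
\end{proof}

Whenever a number $r\geq0$ is fixed, we denote by $Z(c)$ the convex set
$\{\xi\in\cT\,:\,\Phi_{cf}(\xi)\leq r\}$.

\subsection{Proof: flat pieces}\label{s4.5}

Our height functions are not strictly convex. The next lemma shows that their
flat pieces do not obstruct descent.

\begin{lemma}\label{plateau}
Let $r>0$ and $c_0\in\cP$ be such that $H(c_0)<r$. Let $x\in\B^+$, and let $z$
be a point in the window of $xc_0$ with $h(z)\leq r$. Then $z$ belongs to the
window of some $c\geq c_0$ with $H(c)<r$.
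\end{lemma}

\begin{proof}
We use induction on the length of $x$, the case $x=e$ being trivial. Write
$x=x'\sigma_s$. If $H(\sigma_sc_0)<r$, we apply the inductive assumption to
$\sigma_sc_0$ and $x'$. So, assume that $H(\sigma_sc_0)\geq r$ and set
$g=c_0^{-1}\sigma_sc_0$. We claim that
\begin{equation}\label{fixed}
g\text{ fixes }\iota_c(Z(c))\text{ pointwise, for all }c\geq\sigma_sc_0.
\end{equation}
Given this, $z=zg^{-1}$ lies in the window of $xc_0g^{-1}=x'c_0$, and we are
done by induction.

First, let $c=\sigma_sc_0$ and $\xi\in Z(c)$. Suppose that
$\xi(\alpha_s)\neq0$. By Lemma~\ref{fold}\eqref{fold.2}, we may assume that
$\xi(\alpha_s)>0$. By Lemma~\ref{fold}\eqref{fold.1}, we have
$\Phi_{c_0f}\geq r$ on the part of $\cT$ where $\alpha_s$ is negative, with
equality at $s\xi$. So $r$ is a local minimum of the convex function
$\Phi_{c_0f}$ on $\cT$. This contradicts $H(c_0)<r$. Hence $\xi(\alpha_s)=0$,
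and \eqref{shared} gives $\iota_{c_0}(\xi)=\iota_c(\xi)=\iota_{c_0}(\xi)g$.

Now assume \eqref{fixed} for $c$, and let $c'=\sigma_tc$ and $\xi\in Z(c')$. If
$\xi(\alpha_t)\geq0$, then $\iota_{c'}(\xi)\in\iota_c(Z(c))$ by \eqref{shared}.
Let $\xi(\alpha_t)<0$. By Lemma~\ref{fold}\eqref{fold.2} and \eqref{fold.1}, the
segment $L=[\xi,t\xi]$ is contained in $Z(c')$, and $\xi\in Z(c)$. We have
$\iota_{c'}(\xi)=\iota_c(\xi)\,c^{-1}\sigma_tc$. So it is enough to show that
$g$ commutes with $c^{-1}\sigma_tc$.

As $W$ has countably many roots, we can choose $\eta\in L$ such that
$0<\eta(\alpha_t)\leq r$ and each root of $W$ which vanishes at $\eta$ vanishes
on $L$. Such roots are then orthogonal to $\alpha_t$. Both $\eta$ and $t\eta$
lie in $Z(c')$. By Lemma~\ref{fold}\eqref{fold.3} and \eqref{fold.1}, both also
lie in $Z(c)$. Write $\eta=u^{-1}\zeta$, with $\zeta\in\cK$, $J=J(\zeta)$ and
$u\in{}^JW$. Then $g$ fixes
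\[
\iota_c(\eta)=[\sigma_uc,\zeta]\quad\text{and}\quad
\iota_c(t\eta)=\iota_{c'}(\eta)=[\sigma_u\sigma_tc,\zeta].
\]
This means that $y=\sigma_ucgc^{-1}\sigma_u^{-1}$ and $pyp^{-1}$ belong to $\B_J$,
where $p=\sigma_u\sigma_t\sigma_u^{-1}$. For $j\in J$, the root $u^{-1}\alpha_j$
vanishes at $\eta$, so it is orthogonal to $\alpha_t$. By Lemma~\ref{retract},
$p$ commutes with $y$. Hence $c^{-1}\sigma_tc$ commutes with $g$.
\end{proof}

\subsection{Proof: lowering paths}\label{s4.6}

\begin{lemma}\label{lower}
Let $r\geq0$. Set $\cQ=\{c\in\cP\,:\,H(c)<r\}$, if $r>0$, and $\cQ=\cP_{-1}$,
if $r=0$. If two elements of $\cQ$ are joined by a path in $\cP$ on which
$H\leq r$, then they are joined by a path in $\cQ$.
\end{lemma}

\begin{proof}
For a connected component $\cC$ of $\cQ$, let $Y(\cC)$ be the set of all
$[b,\zeta]$ of height at most $r$ with $b\in\cC$.

The sets $Y(\cC)$ are pairwise disjoint. Indeed, let $[b,\zeta]=[b',\zeta]$, with
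$b,b'\in\cQ$. If $r>0$, then $b$ and $b'$ are joined in $\cQ$ through a common
lower bound, by Lemmata~\ref{meet} and \ref{heights}\eqref{heights.2}. If $r=0$,
they are joined through a common upper bound.

Next, let $b\in\cP$, and let $[b,\zeta]$ and $[b,\zeta']$ have height at most
$r$. We claim that
\begin{equation}\label{spread}
[b,\zeta]\in Y(\cC)\quad\text{implies}\quad[b,\zeta']\in Y(\cC).
\end{equation}

Consider the case $r>0$. By Lemmata~\ref{meet} and
\ref{heights}\eqref{heights.2}, there is $c_0\in\cC$ with $c_0\leq b$. By
Lemma~\ref{plateau}, we have $[b,\zeta']=\iota_c(\xi)$, for some $\xi\in\cT$ and
some $c\geq c_0$ with $H(c)<r$. Join $\xi$ by a segment to a point of $\cT$ where
$\Phi_{cf}<r$. By convexity and Lemma~\ref{convex}\eqref{convex.1}, some
$w^{-1}\cK$ contains both $\xi$ and a point where $\Phi_{cf}<r$. Then
$H(\sigma_wc)<r$. Since $\sigma_wc\geq c_0$, we get $\sigma_wc\in\cC$, and so
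$[b,\zeta']=[\sigma_wc,w\xi]\in Y(\cC)$.

Consider the case $r=0$. Set $J=J(\zeta)\cap J(\zeta')$. All roots in $\Pi(bf)$
vanish at $\zeta$ and $\zeta'$, so they are supported on $\bigcup_{s\in J}I_s$.
By Lemma~\ref{image}\eqref{image.2}, we have $b''=\sigma_{w_J}b\in\cQ$. From
$[b'',\zeta]=[b,\zeta]$ we get $b''\in\cC$. So
$[b,\zeta']=[b'',\zeta']\in Y(\cC)$. This proves \eqref{spread}.

By \eqref{spread} and Lemma~\ref{convex}\eqref{convex.1}, for each $c\in\cP$,
the set $\iota_c(Z(c))$ is either contained in $Y(\cC)$ or disjoint from it.
If $c\in\cC$, it intersects $Y(\cC)$. This is clear for $r=0$. For $r>0$, take a
point $[\sigma_wc,\zeta]$ of height $H(c)$ and note that $\sigma_wc\in\cC$.
Finally, the sets $\iota_c(Z(c))$ for neighbors on the given path intersect, by
Lemma~\ref{heights}\eqref{heights.2}. So they all lie in one $Y(\cC)$, and both
ends of the path belong to $\cC$.
\end{proof}

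\begin{corollary}\label{connected}
Any $c,c'\in\cP$ are joined by a path in $\cP$ on which
$H\leq\max(H(c),H(c'))$.
\end{corollary}

\begin{proof}
Assume first that $c$ and $c'$ are joined in $\cP$. By
Lemma~\ref{heights}\eqref{heights.1}, there is a path between them which
minimizes the largest value $r$ of $H$. Lemma~\ref{lower} excludes
$r>\max(H(c),H(c'))$.

Since $H$ vanishes on $\cP_{-1}$, this and the case $r=0$ of Lemma~\ref{lower}
show the following: two elements of $\cP_{-1}$ which are joined in $\cP_0$ are
joined in $\cP_{-1}$. Replacing $f$ by its shifts, we get the same for
$\cP_{m-1}\subset\cP_m$, for all $m$. Each path in $\B$ lies in some $\cP_m$. So
$\cP$ is connected, by descending induction on $m$.
\end{proof}

\subsection{Proof: conclusion}\label{s4.7}

Take $f=\mathtt{x}$, and let $\pi(\alpha_{\mathtt{o}})=\delta\alpha_o$. We have
$\Pi(f)=\Pi(bf)=\{\alpha_{\mathtt{o}}\}$. Hence $[e,\rho]$ and $[b,\rho]$ have
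height $r:=\delta$.

Let $\varpi\in V^*$ be the coefficient at $\alpha_o$. By
Lemma~\ref{fold}\eqref{fold.1} and connectedness of $\cP$, we have
$\Phi_{cf}(\varpi)=\delta$, for all $c\in\cP$. Therefore
$h[c,\zeta]\geq\delta\,\zeta(\alpha_o)$, for all $c\in\cP$ and $\zeta\in\cK$. By
Lemma~\ref{convex}\eqref{convex.3}, the convex set $Z(c)$ is contained in the
countable set $W\rho$. So each window of an element of $\cP$ has at most one
point of height at most $r$.

Join $e$ to $b$ as in Corollary~\ref{connected}. By
Lemma~\ref{heights}\eqref{heights.2}, this point is the same for all windows
along the path. Thus $[e,\rho]=[b,\rho]$. As $J(\rho)=\varnothing$, we get $b=e$.
This proves Theorem~\ref{faithful}.

\section{Recap of quantum groups}\label{s5}

\subsection{Setup and definitions}\label{s5.1}

Our reference is \cite{Lu}. We work over $\Bbbk=\mathbb{Q}(v^{1/2})$. Let
$\bA\subset\Bbbk$ be the local ring at $v^{1/2}=1$. {\em Reduction} always means
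reduction modulo its maximal ideal $(v-1)$.

Let $\mathbf{U}$ be the quantum group of $\fg$, for a root datum with linearly
independent simple roots and simple coroots. We use the standard notation
$E_i$, $F_i$ and $K_i$. Let $\ff$ be Lusztig's algebra with generators
$\theta_i$. We identify it with $\mathbf{U}^+$ via $\theta_i\mapsto E_i$. The
involution $\omega$ of $\mathbf{U}$ sends $E_i$ to $-F_i$ and $K_i$ to $K_i^{-1}$.

The $\bA$-subalgebra $\ff_\bA$ generated by the $\theta_i$ reduces to $U(\fn)$,
see \cite[33.1.3]{Lu}. The algebra $\ff$ has a non-degenerate symmetric form
with $(\theta_i,\theta_i)=(1-v^{-2})^{-1}$, for which multiplication is adjoint
to the twisted comultiplication. Let $\fa\subset\ff$ be the lattice dual to
$\ff_\bA$. It is stable under multiplication, twisted comultiplication and
reversal of monomials. Its reduction is $R$. For
$\kappa=v^{1/2}(1-v^{-2})$, the element $\kappa\theta_i$ reduces to $x_i$.

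Let $T_i$ be the automorphism $T''_{i,1}$ of \cite[37.1.3]{Lu}. For $j\neq i$, we
have
\[
T_i(E_i)=-F_iK_i,\qquad
T_i(E_j)=\sum_{k+l=-c_{i,j}}(-v)^{-l}E_i^{(k)}E_jE_i^{(l)}.
\]
It preserves the divided power form and specializes to $\dot s_i$ on $U(\fg)$.
On homogeneous elements, it commutes with $\omega$ up to a power of $v$, see
\cite[37.2.4]{Lu}. Set
\[
\ff'=(\theta_i\ff)^\perp\qquad\text{and}\qquad\ff''=(\ff\theta_i)^\perp.
\]
Both are subalgebras generated by iterated $v$-commutators of $\theta_i$ with
the $\theta_j$, for $j\neq i$. The map $T_i$ restricts to an isometry from $\ff'$
onto $\ff''$, see \cite[38.1.6 and 38.2.1]{Lu}.

\subsection{The bosonic extension}\label{s5.2}

The algebra $\hA$ of \cite{KKa,KKb}, with $q=v^{-1}$, has generators $f_{i,m}$,
for $i\in I$ and $m\in\mathbb{Z}$. For fixed $m$, they satisfy the quantum Serre
relations. For $m<p$, they satisfy
\[
f_{i,m}f_{j,p}=q^{(-1)^{p-m+1}c_{i,j}}f_{j,p}f_{i,m}
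+\delta_{i,j}\delta_{p,m+1}(1-q^2).
\]
Let $\varphi_m:\ff\to\hA$ be the homomorphism which sends $\kappa\theta_i$ to
$f_{i,m}$. We use the following results of \cite{KKa,KKb}, which hold in any
symmetrizable type.

\begin{enumerate}[(K1)]
\item Multiplication of the $\varphi_m(\ff)$, in decreasing order of $m$, gives a
linear isomorphism $\bigotimes_m\ff\to\hA$. We define {\em total degree} using
this isomorphism and $\deg\theta_i=1$.
\item There are automorphisms $\hat T_i$ of $\hA$ with
$\hat T_i(f_{i,m})=f_{i,m+1}$ and
$\hat T_i\varphi_m(\theta_j)=\varphi_m(T_i\theta_j)$, for $j\neq i$.
\item The algebra $\hA$ has a {\em global basis}. Up to powers of $v^{1/2}$, this
basis contains the $f_{i,m}$ and is permuted by the $\hat T_i$, and each of its
elements has the form
\[
\prod_m\varphi_m(y_m)+\text{terms of smaller total degree},
\]
where the $y_m$ belong to the dual canonical basis, which is an $\bA$-basis of
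$\fa$.
\end{enumerate}

The element $f_{i,m+1}$ commutes past $\varphi_m(\ff)$ by the same rule as
$-\kappa F_iK_i$ commutes past $\mathbf{U}^+$, except that the terms with $K_i^2$
are omitted. Such terms vanish when one computes $T_i$ on the generators of
$\ff'$, as the results lie in $\mathbf{U}^+$. So (K2) gives
\begin{equation}\label{compat}
\hat T_i\varphi_m(y)=\varphi_m(T_iy),\quad\text{for all }y\in\ff'.
\end{equation}

\subsection{Integrable modules}\label{s5.3}

For a dominant weight $\lambda$, let $L(\lambda)$ be the simple integrable
$\mathbf{U}$-module with highest weight $\lambda$. Its weight spaces are finite
dimensional. Its canonical basis spans a $\mathbb{Z}[v^{\pm1}]$-form, which
specializes at $v=1$ to the simple $\fg$-module with highest weight $\lambda$.

There are operators $T_i$ on $L(\lambda)$ which preserve this form, satisfy the
braid relations, and satisfy $T_i(u\eta)=T_i(u)T_i(\eta)$, see
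\cite[Chapters~5, 37 and 39]{Lu}. If $E_i\eta=0$ and $K_i\eta=v^{k+l}\eta$, then
\begin{equation}\label{string}
T_i(F_i^{(k)}\eta)=(-1)^lv^{kl+l}F_i^{(l)}\eta.
\end{equation}
For each $i$, the crystal lattice $\mathcal{L}\subset L(\lambda)$ at $v=\infty$
has a basis which is a union of full strings
$\eta,F_i\eta,F_i^{(2)}\eta,\dots$, with $E_i\eta=0$, see \cite{Kas}. Finally,
for a weight $\mu$ of $L(\lambda)$, the number
$d(\mu)=\frac12\big((\lambda,\lambda)-(\mu,\mu)\big)$ is non-negative and
$\tilde W$-invariant, see \cite[Proposition~11.4]{Kac}.

\section{Unitary representations of the pure Artin group}\label{s6}

\subsection{Two classical limits}\label{s6.1}

Let $\hA_\bA$ be the image of $\bigotimes_m\fa$ in $\hA$. Let
$\mathbf{U}_\bA=\omega(\fa)\cdot\bA[K_i^{\pm1}:i\in I]\cdot\fa$.

\begin{lemma}\label{comm}
Both $\hA_\bA$ and $\mathbf{U}_\bA$ are $\bA$-algebras with commutative
reductions.
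\end{lemma}

\begin{proof}
We first show that $\fa_\nu\subset(v-1)\ff_\bA$, for $\nu\neq0$, by induction on
$\nu$. This is clear for simple roots. If it fails for some other $\nu$, then
there is $y\in\fa_\nu\cap\ff_\bA$ with non-zero image $\bar y\in U(\fn)$.
Lusztig's skew derivations $r_i$ and ${}_ir$ are $1-v^{-2}$ times the adjoints of
the multiplications with $\theta_i$. So $r_i(y)$ and ${}_ir(y)$ belong to
$(v-1)\fa$, and hence to $(v-1)^2\ff_\bA$. By \cite[3.1.6]{Lu},
\[
[y,F_i]=\big(r_i(y)K_i-K_i^{-1}\,{}_ir(y)\big)/(v-v^{-1}).
\]
Thus $\bar y$ commutes with all $f_i$. It then annihilates all highest weight
$\fg$-modules, which forces $\bar y=0$, a contradiction.

Consequently, $(\fa_\nu,\fa_\nu)\subset(v-1)\bA$, for $\nu\neq0$. For
$y,z\in\fa$, the products $y\,\omega(z)$ and $\varphi_m(y)\varphi_{m+1}(z)$ are put
in order by the usual formulae for the Drinfeld and Heisenberg doubles,
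cf. \cite[Section~3.1]{Lu}. Up to signs, reversals and powers of $v$ and the
$K_i$, each term is obtained by comultiplying $y$ and $z$ and pairing some of the
tensor factors. So all terms lie in our lattices. Only the term in which nothing
of positive degree is paired survives reduction, and it reduces to the product
in the opposite order. For $|m-p|>1$, homogeneous elements of $\varphi_m(\fa)$
and $\varphi_p(\fa)$ commute up to a power of $v$.
\end{proof}

We identify the reduction of $\hA_\bA$ with $\cR$, sending $\varphi_m(\fa)$ to the
functions of $n_{-m}$. We also have the algebra homomorphism
$\mathbf{U}_\bA\to R$ which sends each $K_i$ to $1$, and both $y\in\fa$ and
$\omega(y)$ to the reduction of $y$. The action \eqref{action} preserves constant
sequences, so it induces an action on $R$.

\begin{lemma}\label{limit}
The maps $\hat T_i^{\pm1}$ and $T_i^{\pm1}$ preserve $\hA_\bA$ and
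$\mathbf{U}_\bA$, respectively. They induce $\sigma_{s_i}^{\pm1}$ on $\cR$ and on
$R$.
\end{lemma}

\begin{proof}
The reductions of $\ff'_\bA=\ff'\cap\ff_\bA$ and $\ff''_\bA=\ff''\cap\ff_\bA$ contain
the generators $(\mathrm{ad}\,e_i)^ke_j$ of $U(\fn^{s_i})$. By comparison of graded
dimensions, both are equal to $U(\fn^{s_i})$. Hence
\[
\ff_\bA=\theta_i\ff_\bA\oplus\ff'_\bA=\ff_\bA\theta_i\oplus\ff''_\bA.
\]
So $\fa\cap\ff'$ and $\fa\cap\ff''$ are the lattices dual to $\ff'_\bA$ and
$\ff''_\bA$. They reduce to the algebras of left and right $N_{s_i}$-invariant
functions on $N$, respectively. Both of these algebras are identified with the
coordinate algebra of $N^{s_i}$.

The isometry $T_i:\ff'_\bA\to\ff''_\bA$ reduces to $\dot s_i$. Therefore $T_i$ maps
$\fa\cap\ff'$ onto $\fa\cap\ff''$, and this map reduces to
$\phi\mapsto\phi\circ\dot s_i^{-1}$. By Nakayama's lemma, $\fa$ is generated by
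$\kappa\theta_i$ together with either one of these two lattices. Now the claims
for $\hat T_i$ follow by comparing (K2) and \eqref{compat} with \eqref{action}. For
$T_i$, we use instead that $T_i(E_i)=\omega(E_i)K_i$ and that $T_i$ commutes with
$\omega$ up to powers of $v$.
\end{proof}

\subsection{From sequences to the quantum group}\label{s6.2}

For $b\in\B$, let $T_b$ denote the product of the $T_i^{\pm1}$ given by the image
of $b$ in $\B(\tilde W)$.

\begin{proposition}\label{quantum}
If $T_b(E_{\mathtt{o}})=\pm v^nE_{\mathtt{o}}$, for some $n\in\mathbb{Z}$, then $b=e$.
\end{proposition}

\begin{proof}
By Lemma~\ref{limit} for $\hA$ and (K3), the component of $b\mathtt{x}$ of highest
total degree is a non-zero pure tensor in $\bigotimes_kR$. Since $R$ is a domain,
the restriction of this component to constant sequences is non-zero. By
Lemma~\ref{limit} for $\mathbf{U}$, the restriction of $b\mathtt{x}$ to constant
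sequences is $\pm x_{\mathtt{o}}$. So $b\mathtt{x}$ has total degree one.

It has no constant term, as the trivial sequence is a fixed point. Hence
$b\mathtt{x}$ is the function $\pm x_{\mathtt{o}}(n_k)$, for some $k$. The action of
$\B$ preserves the $\alpha_{\mathtt{o}}$-degree in each tensor factor, so $k=0$.
Now apply Theorem~\ref{faithful}.
\end{proof}

\subsection{The representations}\label{s6.3}

Define $\mathbf{t}_i$ on $L(\lambda)$ by
$\mathbf{t}_i=v^{-\max(0,\mu(h_i))}T_i$ on $L(\lambda)_\mu$. The two sides of a braid
relation involve the same coroots, so they acquire the same scalar. Thus the
$\mathbf{t}_i$ define an action of $\B(\tilde W)$, and hence of $\B$. Formula
\eqref{string} becomes
\begin{equation}\label{string2}
\mathbf{t}_i(F_i^{(k)}\eta)=(-1)^lv^{kl+\min(k,l)}F_i^{(l)}\eta.
\end{equation}
Let $\Psi_{\lambda,\mu}$ be the resulting representation of $\PP$ on
$L(\lambda)_\mu$. Hermitian forms are taken with respect to the involution
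$v^{1/2}\mapsto v^{-1/2}$. Such a form is {\em anisotropic} if no non-zero vector
is orthogonal to itself.

\begin{theorem}\label{unitary}
\hspace{1mm}
\begin{enumerate}[$($a$)$]
\item\label{unitary.1} In the canonical basis, $\Psi_{\lambda,\mu}(b)$ has entries
in $\mathbb{Z}[v^{\pm1}]$ and equals $\pm1$ at $v=1$.
\item\label{unitary.2} Each $\Psi_{\lambda,\mu}$ preserves an anisotropic Hermitian
form. In particular, its image has no non-trivial unipotent elements.
\item\label{unitary.3} If $\Psi_{\lambda,\mu}(b)=\pm1$, for all $\lambda$ and $\mu$,
then $b=e$.
\end{enumerate}
\end{theorem}

\begin{proof}
At $v=1$, the operator $\mathbf{t}_i^2$ acts on $L(\lambda)_\mu$ as
$(-1)^{\mu(h_i)}$. The group $\PP$ is generated by the conjugates of the
$\sigma_s^2$. So, at $v=1$, each $b\in\PP$ acts by a sign $\epsilon_b(\mu)$, where
$\epsilon_b$ is a character of the weight lattice. This proves
Claim~\eqref{unitary.1}.

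Consider the Hermitian form on $L(\lambda)$ for which $E_i$ is adjoint to $F_i$,
the weight spaces are orthogonal and the highest weight vector has norm one. At
$v=1$, it becomes the contravariant form of the simple $\fg$-module, which is
positive definite by \cite[Theorem~11.7]{Kac}. Any non-zero vector can be scaled
to have a non-zero reduction, so the form is anisotropic. Strings of different
lengths are orthogonal. For two strings as in \eqref{string}, the product of
$F_i^{(k)}\eta$ and $F_i^{(k)}\eta'$ is that of $\eta$ and $\eta'$ times the quantum
binomial coefficient $[k+l]!/([k]![l]!)$. This is symmetric in $k$ and $l$, so
$\mathbf{t}_i$ is an isometry by \eqref{string2}. An isometry of an anisotropic
form is semi-simple, as orthogonal complements of invariant subspaces are
invariant complements. This proves Claim~\eqref{unitary.2}.

Under the assumption of Claim~\eqref{unitary.3}, the operator $T_b$ acts on
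$L(\lambda)_\mu$ as $\epsilon_b(\mu)v^{a(\mu)}$. Here $a(\mu)$ is a fixed finite sum
of terms $\pm\max(0,\mu(h))$, with $h$ a coroot. In particular, $a$ is linear on
dominant weights. Hence, for some sign and some $n$, the element
$u=T_b(E_{\mathtt{o}})\mp v^nE_{\mathtt{o}}$ annihilates $L(\lambda)_{\lambda-\nu}$
whenever $\lambda$ is sufficiently dominant compared to $\nu$.

This implies $u=0$. Indeed, otherwise write $u$ using the triangular
decomposition, and let $\nu$ be minimal among the degrees of the factors from
$\mathbf{U}^+$ which occur. For sufficiently dominant $\lambda$, the module
$L(\lambda)$ agrees with the Verma module in all relevant weights, and
$L(\lambda)_{\lambda-\nu}$ is dual to $\mathbf{U}^+_\nu$. So the Cartan coefficients
of the terms of $u$ with a factor in $\mathbf{U}^+_\nu$ vanish at all such
$\lambda$. They are therefore zero, a contradiction. Now $b=e$ by
Proposition~\ref{quantum}.
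\end{proof}

\section{The Tits alternative}\label{s7}

\subsection{Main theorem}\label{s7.1}

Call a group {\em small} if it has no non-abelian free subgroups. A finitely
generated subgroup is {\em undistorted} if its word length is bounded by a
multiple of the word length in the ambient group.

\begin{theorem}\label{main}
Let $W$ be the Coxeter group of any Coxeter matrix on a finite set.
\begin{enumerate}[$($a$)$]
\item\label{main.1} Each small subgroup of the pure Artin group $\PP$ is abelian.
\item\label{main.2} Each small subgroup of the Artin group $\B(W)$ is finitely
generated, virtually abelian and undistorted.
\item\label{main.3} Each small subgroup of the singular Artin group
$\mathbf{SG}(W)$ is finitely generated, virtually abelian and undistorted.
\end{enumerate}
\end{theorem}

We prove the three claims in turn. Note that subgroups and quotients of small
groups are small.

\subsection{Proof: the pure Artin group}\label{s7.2}

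Let $\Gamma\subset\PP$ be small. By \cite{Ti}, the linear group
$\Psi_{\lambda,\mu}(\Gamma)$ is virtually solvable. So it has a subgroup of finite
index which is triangularizable over $\overline{\Bbbk}$. Commutators in this
subgroup are unipotent, and hence trivial by
Theorem~\ref{unitary}\eqref{unitary.2}.

Thus, for $x,y\in\Psi_{\lambda,\mu}(\Gamma)$, there is an even $n>0$ such that $x^n$
and $y^n$ commute. By Theorem~\ref{unitary}\eqref{unitary.1}, we have
\[
x=\pm\exp\big(\tfrac1n\log x^n\big)
\]
in matrices over $\mathbb{Q}[[v-1]]$, and similarly for $y$. So $x$ and $y$
commute. Therefore $[\Gamma,\Gamma]$ lies in the kernel of each
$\Psi_{\lambda,\mu}$. It is trivial by Theorem~\ref{unitary}\eqref{unitary.3}. This
proves Theorem~\ref{main}\eqref{main.1}.

As $W$ is linear in characteristic zero, it already follows that all small
subgroups of $\B$ are virtually solvable.

\subsection{Proof: passing to extensions}\label{s7.3}

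Say that a finitely generated group has {\em property $(\ast)$} if all its small
subgroups are finitely generated, virtually abelian and undistorted.

Let $G$ be a finitely generated group with word length $|\cdot|$, and let $G'$ be a
normal subgroup. A {\em gauge} on $G'$ is a function
$\|\cdot\|:G'\to\mathbb{R}_{\geq0}$ such that
\begin{itemize}
\item it is invariant under conjugation by $G$ and bounded by a multiple of
$|\cdot|$;
\item $\|g^n\|=|n|\cdot\|g\|$, for $n\in\mathbb{Z}$, and
$\|gg'\|\leq\|g\|+\|g'\|$, for commuting $g$ and $g'$;
\item its non-zero values are bounded away from zero.
\end{itemize}
A finite sum of gauges is a gauge.

\begin{lemma}\label{extension}
Assume that $G/G'$ has property $(\ast)$, that each small subgroup of $G'$ is
abelian of finite rank, and that each $g\in G'\setminus\{e\}$ has non-zero value
under some gauge. Then $G$ has property $(\ast)$.
\end{lemma}

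\begin{proof}
Let $\Gamma\subset G$ be small and $A=\Gamma\cap G'$. Then $A$ is torsion-free
abelian of finite rank. Each gauge defines a semi-norm on the finite dimensional
space $A\otimes\mathbb{Q}$, and the kernels of these semi-norms have zero
intersection. So a finite sum of gauges gives a gauge $\|\cdot\|$ which is bounded
away from zero on $A\setminus\{e\}$.

It extends to a continuous semi-norm on $A\otimes\mathbb{R}$. Hence $A$ is discrete
in this space, that is, $A$ is a lattice. The extension is a norm, since otherwise
its balls would have infinite volume and, by Minkowski's theorem, would all contain
non-zero lattice points. Consequently, $A$ is undistorted in $G$, and $\Gamma$ acts
on $A$ through a finite group.

The group $\Gamma/A$ is finitely generated and virtually abelian. So $\Gamma$ is
finitely generated and has a subgroup $\Gamma_0$ of finite index which centralizes
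$A$ and satisfies $[\Gamma_0,\Gamma_0]\subset A$. For $x,y\in\Gamma_0$, we have
$[x,y]^{n^2}=[x^n,y^n]$. Thus $n^2\|[x,y]\|$ grows at most linearly in $n$, and
$[x,y]=e$. So $\Gamma_0$ is abelian.

Finally, let $g\in\Gamma$. As $\Gamma/A$ is undistorted in $G/G'$, we can write
$g=g_1a$, where $a\in A$ and $g_1$ has length $O(|g|)$ in $\Gamma$. Then
$|a|=O(|g|)$, so $a$ has length $O(|g|)$ in $A$. Hence $\Gamma$ is undistorted.
\end{proof}

\subsection{Proof: the Artin group}\label{s7.4}

We apply Lemma~\ref{extension} to $G=\B$ and $G'=\PP$. The group $W$ is linear and
acts geometrically on a $\mathrm{CAT}(0)$ space by Moussong's theorem, see
\cite[Chapter~12]{Da}. So it has property $(\ast)$, by \cite{Ti} and
\cite[II.7.8 and III.$\Gamma$.4.10]{BH}.

By \cite[Theorem~1.1]{Oa}, the Salvetti complex of $\B$ is aspherical. Its dimension
is at most $|S|$, so abelian subgroups of $\B$ have rank at most $|S|$. In view of
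Subsection~\ref{s7.2}, it remains to construct gauges.

Extend the degree in $v$ to a homomorphism
$\deg:\overline{\Bbbk}^{\times}\to\mathbb{Q}$ such that $-\deg$ is a valuation. For
$g\in\PP$, set
\[
\|g\|_{\lambda,\mu}=\sup\{|\deg z|\,:\,z\text{ is an eigenvalue of }
\Psi_{\lambda,w\mu}(g),\ w\in W\}.
\]
This is invariant under conjugation by $\B$. It is homogeneous, and it is
subadditive on commuting elements, as these can be triangularized simultaneously.
All spaces $L(\lambda)_{w\mu}$ have the same dimension $n$. By
Theorem~\ref{unitary}\eqref{unitary.1} and the Newton polygon, each non-zero
$|\deg z|$ is at least $1/n$.

Suppose that $F_i^{(k)}\eta$ in \eqref{string2} has weight $\mu'\in\tilde W\mu$. Then
$0\leq d(\mu'+k\alpha_i)=d(\mu)-kl$. So the exponent of $v$ in \eqref{string2} lies
between $0$ and $2d(\mu)$. This gives
\[
\mathbf{t}_i^{\pm1}\mathcal{L}_{\mu'}\subset v^{2d(\mu)}\mathcal{L}_{s_i\mu'},
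\quad\text{for all }i\in I,\ \mu'\in\tilde W\mu.
\]
Each $\sigma_s$ acts as a product of $|X|$ operators $\mathbf{t}_i$. Applying this
to $g$ and $g^{-1}$, we get $\|g\|_{\lambda,\mu}\leq2d(\mu)\,|X|\,|g|$. So
$\|\cdot\|_{\lambda,\mu}$ is a gauge.

Assume that all these gauges vanish at $g$. Then the characteristic polynomials of
$\Psi_{\lambda,\mu}(g)$ and of its inverse have coefficients in $\mathbb{Z}[v^{-1}]$.
By unitarity, the substitution $v\mapsto v^{-1}$ swaps these two polynomials. So
they do not depend on $v$. Evaluating at $v=1$, we see that $\Psi_{\lambda,\mu}(g)$
has a single eigenvalue, equal to $\pm1$. Being semi-simple, it equals $\pm1$. Hence
$g=e$ by Theorem~\ref{unitary}\eqref{unitary.3}. This proves
Theorem~\ref{main}\eqref{main.2}.

\subsection{Proof: the singular Artin group}\label{s7.5}

We apply Lemma~\ref{extension} to $G=\mathbf{SG}(W)$ and the right-angled Artin group
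$G'$ from Lemma~\ref{raag}. The quotient $\B$ has property $(\ast)$ by
Subsection~\ref{s7.4}. Any two elements of $G'$ either commute or generate a
non-abelian free group, see \cite{Ba}. So small subgroups of $G'$ are abelian. Their
rank is at most $|S|$, since $G'$ has a classifying space whose dimension is the
largest size of a clique.

Let $l$ be the word length in the standard generators of $G'$, and set
$\|g\|=\lim_n l(g^n)/n$. This function is homogeneous and subadditive on commuting
elements. It is invariant under conjugation by $G$, as $\B$ permutes the standard
generators. It is bounded by the number of singular letters in any word for $g$.
Finally, it equals the length of a cyclically reduced conjugate of $g$, see
\cite{Se}, so it is at least one for $g\neq e$. Thus it is a gauge which only vanishes
at $e$. This completes the proof of Theorem~\ref{main}.

\subsection{Some consequences}\label{s7.6}

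\begin{corollary}\label{cons}
Let $G$ be an Artin group or a singular Artin group.
\begin{enumerate}[$($a$)$]
\item Each amenable subgroup of $G$ is finitely generated and virtually abelian.
\item Each finitely generated subgroup of $G$ is virtually abelian or has exponential
growth.
\item If $g\in G$ has infinite order and $g^m$ is conjugate to $g^n$, then $|m|=|n|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Amenable groups and groups of subexponential growth are small. For the last claim,
$\langle g\rangle$ is undistorted, so the stable word length of $g$ is positive. Stable
word length is homogeneous and invariant under conjugation.
\end{proof}

Our argument uses infinitely many representations, so it does not show that Artin
groups are linear. Nor does it decide which Artin groups embed into their Hecke
algebras.

\begin{thebibliography}{99999999}
\bibitem[Ba81]{Ba} Baudisch, A. Subgroups of semifree groups. Acta Math. Acad.
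Sci. Hungar. {\bf 38} (1981), 19--28.
\bibitem[Be99]{Be} Bestvina, M. Non-positively curved aspects of Artin groups of
finite type. Geom. Topol. {\bf 3} (1999), 269--302.
\bibitem[Big01]{Big} Bigelow, S. Braid groups are linear. J. Amer. Math. Soc.
{\bf 14} (2001), 471--486.
\bibitem[Bir93]{Bir} Birman, J. New points of view in knot theory. Bull. Amer.
Math. Soc. (N.S.) {\bf 28} (1993), 253--287.
\bibitem[BP23]{BP} Blufstein, M.; Paris, L. Parabolic subgroups inside parabolic
subgroups of Artin groups. Proc. Amer. Math. Soc. {\bf 151} (2023), 1519--1526.
\bibitem[Boa02]{Boa} Boalch, P. $G$-bundles, isomonodromy, and quantum Weyl groups.
Int. Math. Res. Not. {\bf 2002}, no. 22, 1129--1166.
\bibitem[Bou68]{Bou} Bourbaki, N. Groupes et alg\`ebres de Lie. Chapitres IV, V et VI.
Hermann, Paris, 1968.
\bibitem[BT11]{BT} Brav, C.; Thomas, H. Braid groups and Kleinian singularities.
Math. Ann. {\bf 351} (2011), 1005--1017.
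\bibitem[BH99]{BH} Bridson, M.; Haefliger, A. Metric spaces of non-positive
curvature. Springer, Berlin, 1999.
\bibitem[BS72]{BS} Brieskorn, E.; Saito, K. Artin-Gruppen und Coxeter-Gruppen.
Invent. Math. {\bf 17} (1972), 245--271.
\bibitem[CW02]{CW} Cohen, A.; Wales, D. Linearity of Artin groups of finite type.
Israel J. Math. {\bf 131} (2002), 101--123.
\bibitem[Cr99]{Cr} Crisp, J. Injective maps between Artin groups. Geometric group
theory down under, 119--137, de Gruyter, Berlin, 1999.
\bibitem[Da08]{Da} Davis, M. The geometry and topology of Coxeter groups. Princeton
University Press, 2008.
\bibitem[DKP92]{DKP} De Concini, C.; Kac, V.; Procesi, C. Quantum coadjoint action.
J. Amer. Math. Soc. {\bf 5} (1992), 151--189.
\bibitem[Di03]{Di} Digne, F. On the linearity of Artin braid groups. J. Algebra
{\bf 268} (2003), 39--57.
\bibitem[Fr20]{Fr} Fraser, C. Braid group symmetries of Grassmannian cluster
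algebras. Selecta Math. (N.S.) {\bf 26} (2020), Paper No. 17.
\bibitem[GP05]{GP} Godelle, E.; Paris, L. On singular Artin monoids. Contemp. Math.
{\bf 372} (2005), 43--57.
\bibitem[HL24]{HL} Heng, E.; Licata, A. Stability conditions and Artin-Tits groups.
Preprint, 2024.
\bibitem[Hi52]{Hi} Higman, G. Ordering by divisibility in abstract algebras. Proc.
London Math. Soc. (3) {\bf 2} (1952), 326--336.
\bibitem[J-Z22]{JZ} Jonsson, H.; Mazorchuk, V.; Persson Westin, E.; Srivastava, S.;
Stroi{\'n}ski, M.; Zhu, X. Finite quotients of singular Artin monoids and
categorification of the desingularization map. Preprint arXiv:2205.12039.
\bibitem[Kac90]{Kac} Kac, V. Infinite dimensional Lie algebras. Third edition.
Cambridge University Press, 1990.
\bibitem[Kas91]{Kas} Kashiwara, M. On crystal bases of the $q$-analogue of universal
enveloping algebras. Duke Math. J. {\bf 63} (1991), 465--516.
\bibitem[KKOP24a]{KKa} Kashiwara, M.; Kim, M.; Oh, S.-j.; Park, E. Global bases for
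bosonic extensions of quantum unipotent coordinate rings. Preprint arXiv:2406.13160.
\bibitem[KKOP24b]{KKb} Kashiwara, M.; Kim, M.; Oh, S.-j.; Park, E. Braid symmetries on
bosonic extensions. Preprint arXiv:2408.07312.
\bibitem[KKOP25]{KKc} Kashiwara, M.; Kim, M.; Oh, S.-j.; Park, E. Faithful action of
braid group on bosonic extensions. Preprint arXiv:2512.03425.
\bibitem[Kr02]{Kr} Krammer, D. Braid groups are linear. Ann. of Math. (2) {\bf 155}
(2002), 131--156.
\bibitem[vdL83]{vdL} van der Lek, H. The homotopy type of complex hyperplane
complements. Ph.D. Thesis, Nijmegen, 1983.
\bibitem[Lu93]{Lu} Lusztig, G. Introduction to quantum groups. Birkh\"auser, Boston,
1993.
\bibitem[Mari11]{Mar} Marin, I. Residual nilpotence for generalizations of pure braid
groups. Preprint arXiv:1111.5601.
\bibitem[Mart24]{Mart} Martin, A. The Tits alternative for two-dimensional Artin
groups and Wise's power alternative. J. Algebra {\bf 656} (2024), 294--323.
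\bibitem[MP20]{MP} Martin, A.; Przytycki, P. Tits alternative for Artin groups of type
FC. J. Group Theory {\bf 23} (2020), 563--573.
\bibitem[OAI26a]{Oa} OpenAI. Harmonic heights and the Artin $K(\pi,1)$ conjecture.
Preprint, 2026, github.com/openai/math.
\bibitem[OAI26b]{Ob} OpenAI. An Artin group with no geometric $\mathrm{CAT}(0)$ action.
Preprint, 2026, github.com/openai/math.
\bibitem[OAI26c]{Oc} OpenAI. Parabolic intersections in Artin groups. Preprint, 2026,
github.com/openai/math.
\bibitem[OP21]{OP} Osajda, D.; Przytycki, P. Tits Alternative for groups acting
properly on $2$-dimensional recurrent complexes. Adv. Math. {\bf 391} (2021), Paper
No. 107976.
\bibitem[Pa02]{Pa} Paris, L. Artin monoids inject in their groups. Comment. Math. Helv.
{\bf 77} (2002), 609--637.
\bibitem[Se89]{Se} Servatius, H. Automorphisms of graph groups. J. Algebra {\bf 126}
(1989), 34--60.
\bibitem[Ti72]{Ti} Tits, J. Free subgroups in linear groups. J. Algebra {\bf 20}
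(1972), 250--270.
\end{thebibliography}
\end{document}
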